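\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\wt}{\widetilde}
\newcommand{\Su}{S^1_{\mathrm{univ}}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\core}{core}

\title{Orderability of small Dehn surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Dehn surgery on any nontrivial knot in the 3-sphere, along any rational slope in $(-1/3,1/3)$, gives a manifold with left-orderable fundamental group. For fibered knots we obtain the optimal interval $(-1,1)$, and for hyperbolic knots with a lens space surgery we order every surgery that is not an $L$-space. The orders come from an action of the knot group on a circle, which we lift to the line and then cut up and reassemble so that the filling slope acts trivially.
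\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A nontrivial group is \emph{left-orderable} if it has a total order preserved by left multiplication. Following Culler and Dunfield \cite{CD}, we call a closed 3-manifold \emph{orderable} if its fundamental group is left-orderable. This paper is about the Dehn fillings $M(r)$ of a knot exterior $M$ along slopes near the longitude. The motivation is the $L$-space conjecture.

\begin{conjecture}[\cite{BGW, Juh}]\label{conj}
An irreducible $\Q$-homology 3-sphere is orderable if and only if it is not an $L$-space, and this happens if and only if it has a co-orientable taut foliation.
\end{conjecture}

Li and Roberts \cite{LR} showed that every nontrivial knot in $S^3$ has an interval of slopes around $0$ whose surgeries carry co-orientable taut foliations. The conjecture therefore predicts an interval of orderable surgeries. Culler and Dunfield \cite[Theorem 1.2]{CD} found one for knots in $\Z$-homology spheres under two hypotheses: that the Alexander polynomial has a simple root on the unit circle, and that $M$ is \emph{lean}, a restriction on the essential surfaces in $M(0)$. Herald and Zhang \cite{HZ} removed the second hypothesis for nonzero slopes. Our first main result removes both for knots in $S^3$, and gives an interval that does not depend on the knot.

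\begin{theorem}\label{thm:main}
Let $M$ be the exterior of a nontrivial knot $K$ in $S^3$. Then $M(r)$ is orderable for every rational $r\in(-1/3,1/3)$. If $K$ is fibered, then $M(r)$ is orderable for every rational $r\in(-1,1)$.
\end{theorem}

\noindent
The Poincar\'e sphere is $\pm1$-surgery on the two trefoils, so the interval $(-1,1)$ is optimal. Conjecture~\ref{conj} predicts this interval for non-fibered knots too, and we do not reach it. Combining Theorem~\ref{thm:main} with \cite{LR}, and recalling that $L$-spaces have no co-orientable taut foliations, we get:

\begin{corollary}
For every nontrivial knot in $S^3$ there is an $a>0$ such that Conjecture~\ref{conj} holds for all $M(r)$ with $r\in(-a,a)$.
\end{corollary}

Our second main result goes far beyond small slopes. The degeneracy slope is recalled in Section~\ref{sec:fibback}.

\begin{theorem}\label{thm:degen}
Let $K\subset S^3$ be a hyperbolic fibered knot of genus $g$ whose degeneracy slope is an integer $a\geq 2g+1$. Then $M(r)$ is orderable for every rational $r<2g-1$.
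\end{theorem}

\begin{corollary}\label{cor:lens}
If a hyperbolic knot in $S^3$ has a lens space surgery, then each of its surgeries that is not an $L$-space is orderable.
\end{corollary}

In other homology spheres we need a foliation that meets the boundary in circles. Such \emph{longitudinal} foliations are defined in Section~\ref{sec:folback}. Fibrations are examples.

\begin{theorem}\label{thm:hs}
Let $M$ be a hyperbolic $\Z$-homology solid torus with a longitudinal foliation. Then there is an $a>0$ such that $M(r)$ is orderable for every rational $r\in(-a,a)$.
\end{theorem}

\subsection{Sector systems}
Let $V$ be the set of boundary components of the universal cover of $M$. A fibration or longitudinal foliation gives an invariant circular order on $V$. Seen from one $v\in V$, the rest of $V$ falls into intervals that we call sectors, and the sectors at different points are nested like the branches of a tree. We unwrap the circle to a line and rearrange the lifted sectors at every $v$, keeping nearby sectors in their original relative position. Theorem~\ref{thm:fill} says that this can be done so that the filling slope acts trivially.

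The idea of rearranging branches is not new. Calegari and Dunfield \cite{CaD} introduced it as \emph{flipping}, and Boyer, Gordon, and Hu \cite{BGH2} extended it to \emph{recalibration}. Both produce new actions on the circle. A cyclic order on finitely many branches prescribes the denominator of a rotation number, so it can kill the Euler class only under an arithmetic condition on the slope. The new point here is to rearrange on the line, in a way that need not commute with the deck translation. The arithmetic condition then disappears.

We borrow three further ideas. Our axioms resemble the projection axioms of \cite{BBF}, and Lemma~\ref{lem:normal} is in the spirit of rotating families \cite{DGO}. The sectors of Section~\ref{sec:fol} are modeled on the laminations that Calegari and Dunfield build from the branching of a foliation \cite{CaD, Cal}. Finally, universal circles of Gabai's foliations were used to study boundary slopes in \cite{BGH1}.

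\subsection{Applicability and earlier work}
Most known intervals of orderable slopes come from representations to $\wt{\mathrm{PSL}}_2\R$. They require a suitable root of the Alexander polynomial or a real place of the trace field \cite{CD, HZ, Gao}, or else an explicit family of knots. Liu \cite{Liu} recently deformed abelian representations at roots of odd order, and conjectured that all small surgeries on nontrivial $L$-space knots have such representations. Theorem~\ref{thm:main} gives the orderability that his conjecture would imply, though not the representations.

For fibered manifolds, Zung \cite{Zung} and Zhao \cite{Zhao} ordered large families of fillings when the invariant foliations of the monodromy are co-orientable. We need no such assumption. Zhao obtained the range $r<2g-1$ for $L$-space knots whose stable foliation is co-orientable and has no interior singularities, such as the $(-2,3,2k+1)$-pretzel knots; there $a=4g-2$. He left open the slopes in $(24,27)$ for $o9_{19364}$, which has $g=14$ and $a=48$. These now follow from Theorem~\ref{thm:degen}.

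For arbitrary knots in $S^3$, Boyer, Gordon, and Hu \cite{BGH3} ordered all but at most four of the surgeries $p/q$ with $|p|\in\{1,2\}$. They use the pseudo-Anosov flows of Gabai and Mosher, whose construction is not fully published. We quote their theorem only for the two slopes $\pm1/4$ in Theorem~\ref{thm:main}, and nothing else here depends on those flows.

Outside $S^3$, not every knot exterior has a longitudinal foliation. So there Theorem~\ref{thm:hs} complements the theorems of \cite{CD, HZ} and does not contain them.

\subsection{Outline of the paper}
Section~\ref{sec:back} collects the results we quote. Section~\ref{sec:sectors} defines sector systems and states the filling theorem. Section~\ref{sec:fib} works out the fibered examples and deduces Theorem~\ref{thm:degen} and Corollary~\ref{cor:lens}. The filling theorem is proved in Section~\ref{sec:fill}, and Section~\ref{sec:fol} builds sector systems from foliations. Section~\ref{sec:main} proves Theorems~\ref{thm:main} and \ref{thm:hs}, and Section~\ref{sec:open} lists open questions.

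\section{Background}\label{sec:back}

\subsection{Conventions}
Throughout, $M$ is a $\Z$-homology solid torus, that is, the exterior of a knot in a $\Z$-homology 3-sphere. We assume that $M$ is irreducible with incompressible boundary. Put $\Gamma=\pi_1(M)$ and $P=\pi_1(\partial M)$. Fix a basis $(\mu,\lambda)$ of $P$ with $\lambda$ null-homologous in $M$, using the standard one for knots in $S^3$. We identify the primitive class $\alpha=p\mu+q\lambda$ with the slope $p/q$, and write $\Delta$ for the distance between slopes.

\begin{theorem}[{\cite[Theorem 1.1]{BRW}}]\label{thm:brw}
A closed orientable irreducible 3-manifold is orderable if its fundamental group has a nontrivial homomorphism to a left-orderable group.
\end{theorem}

The group of order-preserving bijections of a linearly ordered set is left-orderable if it is nontrivial. So it is enough to find a nontrivial action on such a set. At most three fillings of $M$ are reducible \cite{GL96}. For a nontrivial knot in $S^3$, the filling $M(r)$ is irreducible if $r$ is not an integer \cite{GL87} or if $r=0$ \cite{Gab}.

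\subsection{Fibered knots}\label{sec:fibback}
Suppose $M$ is hyperbolic and fibered. The suspension of the pseudo-Anosov monodromy has closed orbits on $\partial M$. Their common slope $\delta$ is the \emph{degeneracy slope}.

\begin{theorem}\label{thm:fibfacts}
Let $M$ be hyperbolic and fibered.
\begin{enumerate}
\item[(a)] {\rm\cite{GO}} If $\Delta(\alpha,\delta)\geq2$, then $M(\alpha)$ is irreducible with infinite fundamental group.
\item[(b)] {\rm\cite{Gab97}; see also \cite{KR}.} For a knot in $S^3$, either $\delta=\mu$ or $\delta=a\mu+\lambda$ with $|a|\geq2$.
\item[(c)] {\rm\cite[Theorem 4.7]{Rob}} For a knot in $S^3$ with $\delta=\mu$, the filling $M(r)$ has a co-orientable taut foliation for every $r\in\Q$.
\end{enumerate}
\end{theorem}

\subsection{Foliations and universal circles}\label{sec:folback}
We call a foliation of $M$ \emph{longitudinal} if it is co-oriented, taut, of finite depth, transverse to $\partial M$, and meets $\partial M$ in a foliation by circles. The only consequence of finite depth that we use is that the closure of each leaf contains a compact leaf.

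\begin{theorem}[{\cite[Theorem 3.1]{Gab}}]\label{thm:gabai}
Every minimal genus Seifert surface of a nontrivial knot in $S^3$ is a leaf of a longitudinal foliation of its exterior.
\end{theorem}

Now let $\cF$ be a co-oriented taut foliation of a closed oriented 3-manifold $Y$. By a \emph{leaf of $\wt Y$} we mean a leaf of the lifted foliation. Each such leaf is a plane separating $\wt Y$ into a positive and a negative side, and a transversal meets it at most once. Two leaves are \emph{comparable} if some transversal meets both. If all leaves of $\cF$ are conformally hyperbolic, they carry a continuous family of hyperbolic metrics \cite{Can}. Each leaf $L$ of $\wt Y$ then has a circle at infinity $\partial L$.

A map between circles is \emph{monotone} if it is continuous of degree one with connected fibers. Its \emph{gaps} are the maximal open arcs on which it is constant, and its \emph{core} is the complement of the gaps.

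\begin{theorem}[{Thurston, Calegari--Dunfield \cite[Theorem 6.2]{CaD}}]\label{thm:univ}
Suppose $\cF$ has hyperbolic leaves. Then there are an orientation-preserving action of $\pi_1(Y)$ on a circle $\Su$ and an equivariant family of monotone maps $\phi_L\colon\Su\to\partial L$ with the following property. If $L$ and $L'$ are incomparable, then $\core(\phi_L)$ lies in the closure of a single gap of $\phi_{L'}$.
\end{theorem}

\section{Sector systems}\label{sec:sectors}

Let $V=\Gamma/P$ be the set of boundary components of $\wt M$. We call its elements \emph{cusps}, and write $v_0$ for the one fixed by $P$. For $\gamma\in P$ and $v=gv_0$, put $\gamma_v=g\gamma g^{-1}$.

Suppose $V$ has a $\Gamma$-invariant circular order. Cutting at $v$ gives a linear order on $V\setminus\{v\}$. Suppose also that $b\colon V\setminus\{v_0\}\to\R$ is a nondecreasing function with
\[
b(\gamma x)=b(x)+\iota(\gamma)\qquad\text{for all }\gamma\in P,
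\]
where $\iota\colon P\to\R$ is a homomorphism. For $v=gv_0$, define the \emph{turn} at $v$ by
\[
t_v(x,y)=b(g^{-1}y)-b(g^{-1}x)\qquad\text{for }x,y\neq v,
\]
and put $t_v(x,y)=0$ if $v\in\{x,y\}$. This does not depend on the choice of $g$. For $x\neq v$, the \emph{sector} at $v$ containing $x$ is the interval
\[
B_v(x)=\{y\neq v: t_v(x,y)=0\}.
\]
A turn is \emph{large} if its absolute value exceeds $1$.

\begin{definition}
These data form a \emph{sector system} if $1\in\iota(P)$ and:
\begin{enumerate}
\item[(S1)] $B_u(v)\cup B_v(u)=V$ whenever $u\neq v$;
\item[(S2)] for each pair $x,y$, the turn $t_v(x,y)$ is large for only finitely many $v$.
\end{enumerate}
\end{definition}

Unwrap the circular order to a linearly ordered set $\wt V$, with positive deck translation $z$. The action of $\Gamma$ lifts to $\wt V$, because its Euler class lies in $H^2(\Gamma;\Z)=0$. Given a lift, define a homomorphism $\tau\colon P\to\Z$ by $\gamma\tilde v_0=z^{\tau(\gamma)}\tilde v_0$. Changing the lift by an element of $H^1(\Gamma;\Z)$ fixes $\tau(\lambda)$ and changes $\tau(\mu)$ by an arbitrary integer.

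Here is our tool for constructing orders. It is proved in Section~\ref{sec:fill}.

\begin{theorem}\label{thm:fill}
Suppose $M$ has a sector system. Let $\alpha\in P$ be primitive with $|\iota(\alpha)|>2$, and suppose that some lift satisfies
\[
0<-\tau(\alpha)/\iota(\alpha)<1.
\]
Then $\pi_1(M(\alpha))$ acts nontrivially on a linearly ordered set by order-preserving bijections.
\end{theorem}

\begin{corollary}\label{cor:fill}
Suppose $M$ has a sector system and $\alpha=p\mu+q\lambda$ is primitive with $p\neq0$. If $|\iota(\alpha)|>\max(2,|p|)$, then $\pi_1(M(\alpha))$ has a nontrivial left-orderable quotient.
\end{corollary}

\begin{proof}
As the lift varies, $\tau(\alpha)$ runs over a coset of $p\Z$. The open interval between $0$ and $-\iota(\alpha)$ is longer than $|p|$, so it meets this coset.
\end{proof}

\section{The fibered examples}\label{sec:fib}

\begin{proposition}\label{prop:fib}
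Let $M$ be hyperbolic and fibered, with fiber of genus $g$. Then $M$ has a sector system in which $\iota$ maps $P$ onto $\Z$ with kernel $\langle\delta\rangle$. In particular $|\iota(\alpha)|=\Delta(\alpha,\delta)$. We have $\iota(\lambda)\neq0$, and if signs are chosen so that $\iota(\lambda)>0$, then $\tau(\lambda)=1-2g$.
\end{proposition}

\begin{proof}
Give the interior of the fiber $F$ a complete hyperbolic metric of finite area. The action of $\pi_1(F)$ on $\partial\mathbb H^2$ extends to $\Gamma$, and $V$ is identified with the set of parabolic points. This gives the circular order.

The group $\Gamma$ preserves the set of endpoint pairs of the lifted stable geodesic lamination, and none of these endpoints is parabolic. Each cusp $v$ is an accumulation point of the vertices of exactly one complementary ideal polygon $R_v$. Let $p_i$, for $i\in\Z$, be the vertices of $R_{v_0}$ in increasing order. The group $P$ shifts the indices. The shift is zero exactly on $\langle\delta\rangle$, and it is nonzero on $\lambda$. Let $k>0$ generate the group of shifts, and put $b(x)=\lfloor i/k\rfloor$ for $x\in(p_i,p_{i+1})$. Then $\iota$ is as claimed.

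For $u\neq v$, the polygon $R_v$ lies behind one side of $R_u$, and $R_u$ lies behind one side of $R_v$. The open arcs behind these two sides contain every cusp between them. This proves (S1).

Suppose $t_v(x,y)$ is large, and use the upper half-plane with $v=\infty$. At least two vertices of $R_v$ lie between $x$ and $y$. The distances between consecutive vertices are periodic, so they are bounded below. Hence the geodesic $xy$ meets the horoball at $v$ in a fixed $\pi_1(F)$-invariant family of (possibly overlapping) horoballs. A geodesic joining two cusps meets only finitely many of these. This proves (S2).

Finally, $\lambda$ is a product of $g$ commutators in the Fuchsian group $\pi_1(F)$, and its canonical lift has translation number $\pm(2g-1)$. When $\iota(\lambda)>0$, the parabolic $\lambda$ moves every non-fixed point forward. If the sign were positive, the lift would therefore move every point of $\R$ by at least $2g-1$. No product of $g$ commutators of lifted circle homeomorphisms does so \cite[Theorem 2.3]{EHN}.
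\end{proof}

Corollary~\ref{cor:fill} and Theorem~\ref{thm:fibfacts}(a) now give:

\begin{corollary}\label{cor:fib}
If $M$ is hyperbolic and fibered and $\alpha\neq\pm\lambda$, then $M(\alpha)$ is orderable whenever $\Delta(\alpha,\delta)>\max\big(2,\Delta(\alpha,\lambda)\big)$.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:degen}]
After changing the signs of both $\mu$ and $\lambda$ if necessary, we have $\iota(\lambda)=a$ and $\iota(\mu)=-1$. Choose the lift with $\tau(\mu)=1$. For $r=p/q<2g-1$ with $q>0$, we get
\[
\iota(\alpha)=q(a-r)>2\qquad\text{and}\qquad -\frac{\tau(\alpha)}{\iota(\alpha)}=\frac{2g-1-r}{a-r}\in(0,1).
\]
The filling is irreducible by Theorem~\ref{thm:fibfacts}(a), so Theorems~\ref{thm:fill} and \ref{thm:brw} apply.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lens}]
The lens space slope is an integer $p$ by \cite{CGLS}, and after mirroring we may take $p>0$. The knot is fibered \cite{Ni}, and its surgeries that are not $L$-spaces are those with $r<2g-1$ \cite{OS}. A lens space has finite fundamental group and no taut foliation. So Theorem~\ref{thm:fibfacts} shows that $\delta$ is an integer $a$ with $|a-p|\leq1$.

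Greene \cite[Theorem 1.4]{Gre} proved that $2g-1\leq p-2\sqrt{(4p+1)/5}$ unless the knot is a trefoil. Hence $p\geq2g+2$, so $a\geq2g+1$ and Theorem~\ref{thm:degen} applies.
\end{proof}

\section{Proof of the filling theorem}\label{sec:fill}

Fix $\alpha$ and a lift as in Theorem~\ref{thm:fill}, and put
\[
n=|\iota(\alpha)|>2,\qquad \theta=-\tau(\alpha)/\iota(\alpha)\in(0,1).
\]
The number $n$ need not be an integer. Let $N$ be the subgroup generated by all the $\alpha_v$, so that $\pi_1(M(\alpha))=\Gamma/N$. For $x,y\neq v$ we have $t_v(x,\alpha_v^jy)=t_v(x,y)+j\iota(\alpha)$.

We will attach a linearly ordered set $W_v$ to each cusp, and define an $N$-invariant projection from $W=\bigsqcup_vW_v$ to each $W_v$. The main point is that no two projections disagree about the order of two elements.

\subsection{Betweenness}
We say that $v$ is \emph{between} $x$ and $y$ if $t_v(x,y)\neq0$. The next lemma uses only (S1).

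\begin{lemma}\label{lem:between}
\begin{enumerate}
\item[(a)] Let $v$ be between $x$ and $y$. Then $B_x(v)=B_x(y)$ and $B_y(v)=B_y(x)$. For every $u\neq v$ we have $t_u(x,y)=t_u(x,v)+t_u(v,y)$, and at most one of the two terms is nonzero.
\item[(b)] At most one cusp has three given cusps in three different sectors.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $u\neq v$. At least one of $x$ and $y$ lies outside $B_v(u)$, and so lies in $B_u(v)$ by (S1). The cases $u=x$ and $u=y$ give the first assertion. In the other cases, turns at $u$ are additive and one of the terms vanishes.

For (b), suppose $u$ has this property and let $v\neq u$. Two of the three cusps lie outside $B_u(v)$, so both lie in $B_v(u)$.
\end{proof}

By (a), the cusps between $x$ and $y$ are linearly ordered, with $u$ preceding $v$ when $u$ is between $x$ and $v$. In that case $v$ is between $u$ and $y$. As for a geodesic in a tree, passing to a subsegment does not change the turns at its interior points.

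Call the pair $(x,y)$ \emph{direct} if none of its turns is large. Call it \emph{reduced} if none of its turns is a nonzero multiple of $n$. Direct pairs are reduced.

\subsection{Reordering the lifted sectors}
Let $B$ be a sector at $v$. A \emph{lift} of $B$ is the set of lifts of points of $B$ that lie in one interval $(\tilde v,z\tilde v)$ of $\wt V$. The lifts of sectors at $v$ are called the \emph{letters} at $v$. The interval between two consecutive lifts of $B$ is a \emph{hole} of $B$, and it contains exactly one lift of $v$. By (S1),
\begin{equation}\label{eq:hole}
\text{each hole of $B_u(v)$ lies in a single letter at $v$.}
\end{equation}

Let $W_v$ be the set of letters at $v$ modulo $\langle\alpha_v\rangle$. We use the same symbol for a letter and its class. The \emph{type} of a sector, or of any of its lifts, is the $\langle\alpha_v\rangle$-orbit of that sector. Thus $B_v(x)$ and $B_v(y)$ have the same type exactly when $t_v(x,y)\in n\Z$. The group $\Gamma$ acts on $W=\bigsqcup_vW_v$, and $\alpha_v$ acts trivially on $W_v$.

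\begin{lemma}\label{lem:order}
There is a $\Gamma$-invariant family of linear orders $\prec$ on the sets $W_v$ such that:
\begin{enumerate}
\item[(a)] the lifts of each sector form an increasing sequence that is unbounded in both directions;
\item[(b)] if $0<|t_v(x,y)|\leq1$, then $\prec$ agrees with the order of $\wt V$ on the lifts of $B_v(x)$ and $B_v(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to define a $P$-invariant order on $W_{v_0}$. If $\ell$ is the lift of $B$ in $(z^k\tilde v_0,z^{k+1}\tilde v_0)$, put
\[
f(\ell)=k+\theta\, b(B).
\]
Each $\gamma\in P$ shifts $f$ by $\tau(\gamma)+\theta\iota(\gamma)$. This shift is zero for $\gamma=\alpha$, so $f$ descends to $W_{v_0}$. It is nonzero when $\iota(\gamma)=1$, because $\theta\notin\Z$. Hence every nontrivial element of $P/\langle\alpha\rangle\cong\Z$ shifts $f$ by a nonzero amount. So distinct elements of $W_{v_0}$ with the same value of $f$ lie in different $P$-orbits.

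Order $W_{v_0}$ by $f$, breaking ties with a fixed ordering of the set of orbits. Then (a) holds because $f(z\ell)=f(\ell)+1$. Part (b) holds because $0<\theta|t_v(x,y)|<1$.
\end{proof}

\subsection{Transport}
For $x\neq v$, define $s_{xv}\colon W_x\to W_v$ as follows. Given $w\in W_x$, take the first lift $\wt B$ of $B_x(v)$ with $w\preceq\wt B$. Let $\tilde x$ be the lift of $x$ in the hole just before $\wt B$. Then $s_{xv}(w)$ is the letter at $v$ containing $\tilde x$. It has the type of $B_v(x)$, and the family of maps $s_{xv}$ is $\Gamma$-equivariant.

\begin{lemma}\label{lem:subdivide}
If $0<|t_u(x,v)|\leq1$, then $s_{xv}=s_{uv}\circ s_{xu}$.
\end{lemma}

\begin{proof}
Since $B_x(u)=B_x(v)$, the letters $s_{xu}(w)$ and $s_{xv}(w)$ are defined by the same lift $\tilde x$. The letter $\ell=s_{xu}(w)$ is a lift of $B_u(x)$. By Lemma~\ref{lem:order}(b), the first lift of $B_u(v)$ after $\ell$ is the same in $W_u$ as in $\wt V$. So the lift of $u$ that defines $s_{uv}(\ell)$ lies in the same hole of $B_u(v)$ as $\tilde x$. Now apply \eqref{eq:hole}.
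\end{proof}

For $x\neq v$, let $y_1,\dots,y_k$ be the cusps at which $(x,v)$ has a large turn, listed in order. There are finitely many by (S2). Put
\[
\Phi_{xv}=s_{y_kv}\circ\dots\circ s_{y_1y_2}\circ s_{xy_1},
\]
which is $s_{xv}$ for a direct pair. Let $\Phi_{vv}$ be the identity. For $x\neq v$, the values of $\Phi_{xv}$ have the type of $B_v(x)$. By Lemma~\ref{lem:subdivide},
\begin{equation}\label{eq:compose}
\Phi_{xv}=\Phi_{uv}\circ\Phi_{xu}\qquad\text{whenever $u$ is between $x$ and $v$.}
\end{equation}

\subsection{Normal forms}
Call a real number \emph{good} if it lies in $(-n/2,n/2]$, and \emph{bad} otherwise. Fix a cusp $o$. An element $w\in W_x$ is \emph{normal} with respect to $o$ if every turn $t_u(o,x)$ is good.

\begin{lemma}\label{lem:normal}
Each $N$-orbit in $W$ contains a normal element, and it is unique up to $\langle\alpha_o\rangle$.
\end{lemma}

\begin{proof}
Define
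\[
\omega(t)=\max\big(\lceil|t|\rceil-1,\,0\big)+\begin{cases}1/2&\text{if $t$ is bad,}\\0&\text{if $t$ is good,}\end{cases}
\qquad d(x,y)=\sum_u\omega\big(t_u(x,y)\big).
\]
Since $n>2$, the function $\omega$ has the following properties.
\begin{itemize}
\item It vanishes on $[-1,1]$, and $\omega(s+t)\leq\omega(s)+\omega(t)+3/2$.
\item If $t$ is bad and $t'$ is the good number congruent to $t$ modulo $n$, then $\omega(t')<\omega(t)$.
\item If $t$ is a nonzero multiple of $n$, then $\omega(t)\geq5/2$.
\end{itemize}
By (S2), $d$ takes values in $\frac12\Z_{\geq0}$. For $v\notin\{x,y\}$ we have
\begin{align}
d(x,y)&=d(x,v)+\omega\big(t_v(x,y)\big)+d(v,y)&&\text{if }t_v(x,y)\neq0,\label{eq:d1}\\
d(x,y)&\leq d(x,v)+3/2+d(v,y)&&\text{if }t_v(x,y)=0.\label{eq:d2}
\end{align}
The first follows from Lemma~\ref{lem:between}(a). For the second, note that $\omega(t_u(x,y))\leq\omega(t_u(x,v))+\omega(t_u(v,y))$ unless $u$ has $x,v,y$ in three different sectors, and use Lemma~\ref{lem:between}(b).

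The \emph{complexity} of $w\in W_x$ is $d(o,x)$. A \emph{move at $u$} replaces $w$ by $\alpha_u^jw$ for some $j$. Moves at $o$ preserve complexity and permute the other moves, so we work modulo $\langle\alpha_o\rangle$. A move at $x$ does nothing. The moves at $u\notin\{o,x\}$ change $t_u(o,x)$ by arbitrary multiples of $n$. Such a move is a \emph{reduction} if it changes this turn from bad to good. By \eqref{eq:d1} and \eqref{eq:d2}, reductions lower complexity. So every element can be reduced to a normal one.

\smallskip
\emph{Claim.} The results of two reductions of $w\in W_x$ are joined by moves through elements of complexity less than $d(o,x)$.

Let the reductions be $g\in\langle\alpha_u\rangle$ and $h\in\langle\alpha_v\rangle$, where $u$ precedes $v$ between $o$ and $x$. The element $ghw$ differs from $hw$ by a move at $u$, and from $gw$ by a move at $gv$. So it suffices to show that $d(o,ghx)<d(o,x)$.

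Put $t=t_u(o,x)=t_u(o,v)$ and $s=t_u(v,hx)$. If $s=0$, then either $g$ fixes $hx=u$, or $g$ is a reduction of $hw$. In both cases we are done.

Suppose $s\neq0$. By (S1) we have $hx\in B_v(u)=B_v(o)$, so $t_v(o,x)$ is a nonzero multiple of $n$. Then \eqref{eq:d1} gives
\begin{gather*}
d(o,x)\geq d(o,u)+\omega(t)+5/2+d(v,x),\\
d(v,x)=d(v,hx)\geq\omega(s)+d(u,hx).
\end{gather*}
Also $t_u(o,ghx)=t'+s$, where $t'$ is the good number congruent to $t$. Whether or not this turn vanishes, \eqref{eq:d1} and \eqref{eq:d2} give
\[
d(o,ghx)\leq d(o,u)+\omega(t')+\omega(s)+3/2+d(u,hx)<d(o,x).
\]
This proves the claim.

\smallskip
We now prove two statements together by induction on $D$:
\begin{enumerate}
\item[(i)] all complete reductions of an element of complexity at most $D$ end at the same normal form;
\item[(ii)] a move between elements of complexity at most $D$ preserves the normal form.
\end{enumerate}
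The claim and (ii) for smaller $D$ give (i). The two ends of a nontrivial move at $u$ each equal, or reduce at $u$ to, one and the same element. So (i) gives (ii). As moves generate the action of $N$, the lemma follows.
\end{proof}

\subsection{Projections}
Define $\pi_v\colon W\to W_v$ as follows. Given $w$, choose $w'\in W_{x'}$ in its $N$-orbit that is normal with respect to $v$, and put $\pi_v(w)=\Phi_{x'v}(w')$. This is well defined by Lemma~\ref{lem:normal}, since $\alpha_v$ acts trivially on $W_v$. The map $\pi_v$ is $N$-invariant, it is the identity on $W_v$, and $\pi_{gv}(gw)=g\pi_v(w)$ for all $g\in\Gamma$.

\begin{lemma}\label{lem:proj}
\begin{enumerate}
\item[(a)] If $w\in W_x$ and $(x,v)$ is reduced, then $\pi_v(w)=\Phi_{xv}(w)$.
\item[(b)] Let $(u,v)$ be reduced with $u\neq v$. If $w\in W_u$, or if $\pi_u(w)$ does not have the type of $B_u(v)$, then $\pi_v(w)=\Phi_{uv}(\pi_u(w))$.
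\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take $o=v$ and apply a reduction $g\in\langle\alpha_u\rangle$. The new turn at $u$ is again not a multiple of $n$. So $u$ is between $gx$ and $v$, and $(gx,v)$ is reduced by Lemma~\ref{lem:between}(a). Since $g$ acts trivially on $W_u$, equation \eqref{eq:compose} gives
\[
\Phi_{gx,v}(gw)=\Phi_{uv}\big(g\,\Phi_{xu}(w)\big)=\Phi_{xv}(w).
\]
Repeat until the element is normal.

For (b), we may assume that $w\in W_x$ is normal with respect to $u$. If $x=u$, apply (a). Otherwise $\pi_u(w)$ has the type of $B_u(x)$, so $t_u(x,v)\notin n\Z$. Then $u$ is between $x$ and $v$, and $(x,v)$ is reduced. Apply (a) and \eqref{eq:compose}.
\end{proof}

\begin{lemma}\label{lem:agree}
There are no $w,w'\in W$ and $u,v\in V$ with $\pi_u(w)\prec\pi_u(w')$ and $\pi_v(w)\succ\pi_v(w')$.
\end{lemma}

\begin{proof}
Suppose there are. For $g\in N$ we have $\pi_{gv}=g\pi_v$. So by Lemma~\ref{lem:normal} we may translate $v$ to make $(u,v)$ reduced. Clearly $u\neq v$.

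Let $y$ be a cusp at which $(u,v)$ has a large turn. The sectors $B_y(u)$ and $B_y(v)$ have different types. If $\pi_y(w)=\pi_y(w')$, then this element fails to have one of those types. Lemma~\ref{lem:proj}(b) then gives $\pi_u(w)=\pi_u(w')$ or $\pi_v(w)=\pi_v(w')$, which is false. So every such $\pi_y$ orders $w$ and $w'$ strictly. The order must then reverse between two consecutive terms of the sequence $u,y_1,\dots,y_k,v$. Hence we may assume that $(u,v)$ is direct.

Number the lifts of $u$ and $v$ so that $\tilde u_k<\tilde v_k<\tilde u_{k+1}$. Let $B_k$ be the letter at $u$ containing $\tilde v_k$, and let $C_k$ be the letter at $v$ containing $\tilde u_k$. The union of the graphs of $s_{uv}$ and $s_{vu}$ in $W_u\times W_v$ is
\[
\Sigma=\{(\ell,C_k): B_{k-1}\prec\ell\preceq B_k\}\ \cup\ \{(B_k,\ell'): C_k\prec\ell'\preceq C_{k+1}\},
\]
where $k$ ranges over $\Z$. This staircase is totally ordered in the product order. So we get a contradiction once we show that $(\pi_u(w),\pi_v(w))\in\Sigma$ for every $w\in W$.

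We may assume that $w\in W_x$ is normal with respect to $u$. If $x=u$, or if $B_u(x)$ and $B_u(v)$ have different types, then the pair lies on the graph of $s_{uv}$ by Lemma~\ref{lem:proj}(b). Otherwise, apply a power of $\alpha_u$ to arrange that $x\in B_u(v)$. If $x=v$, or if $v$ is between $u$ and $x$, then the pair lies on the graph of $s_{vu}$ by Lemma~\ref{lem:proj}(a) and \eqref{eq:compose}.

It remains to treat $x\in B_u(v)\cap B_v(u)$. Every turn of $(x,v)$ has absolute value at most $n/2+1<n$, so $(x,v)$ is reduced. Our pair is therefore $(\Phi_{xu}(w),\Phi_{xv}(w))$.

Suppose $(x,u)$ or $(x,v)$ has a large turn at $y$. Since $|t_y(u,v)|\leq1$, the cusp $y$ is between $x$ and $u$, and also between $x$ and $v$. Replacing $x$ by $y$ and $w$ by $\Phi_{xy}(w)$ preserves the pair, keeps us in $B_u(v)\cap B_v(u)$, and lowers the total number of large turns. So we may assume that the pair is $(s_{xu}(w),s_{xv}(w))$.

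If $B_x(u)=B_x(v)$, then these two letters contain the same lift of $x$. The pair is then $(B_k,C_k)$ or $(B_k,C_{k+1})$ for some $k$, and both lie in $\Sigma$.

Otherwise $0<|t_x(u,v)|\leq1$. Let $\ell$ be the first lift of $B_x(u)$ or $B_x(v)$ with $w\preceq\ell$. Replacing $w$ by $\ell$ does not change the pair. By symmetry we may assume that $\ell$ is a lift of $B_x(u)$, say the one containing $\tilde u_k$. The lift of $x$ just before $\ell$ lies in $(\tilde u_{k-1},\tilde u_k)$, so $s_{xu}(\ell)=B_{k-1}$. Also $\ell=s_{ux}(B_k)$, so Lemma~\ref{lem:subdivide} gives $s_{xv}(\ell)=s_{uv}(B_k)=C_k$. Finally, $(B_{k-1},C_k)\in\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fill}]
Write $w\leq w'$ if $\pi_v(w)\preceq\pi_v(w')$ for all $v$. This is a $\Gamma$-invariant preorder on $W$, and it is total by Lemma~\ref{lem:agree}. So $\Gamma$ acts on the associated linearly ordered quotient of $W$. The subgroup $N$ acts trivially there, because each $\pi_v$ is $N$-invariant. The set $W_{v_0}$ embeds in the quotient, and $P$ acts on it nontrivially by the proof of Lemma~\ref{lem:order}.
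\end{proof}

\section{Sector systems from foliations}\label{sec:fol}

Let $M_0$ be the JSJ piece of $M$ that contains $\partial M$. This section proves the following.

\begin{proposition}\label{prop:fol}
Suppose $M_0$ is hyperbolic, and $M$ has a longitudinal foliation with a compact leaf $S\subset M_0$ that is not a fiber of $M$. Then $M$ has a sector system with $\iota(\lambda)=1$.
\end{proposition}

\subsection{Leaves and cusps}
A closed leaf would separate $M$, contradicting tautness. So each compact leaf has boundary, consisting of coherently oriented circles. Such a leaf is nonseparating, so it represents a primitive class and is a Seifert surface. Its Euler characteristic is negative. By finite depth, every leaf meets $\partial M$. By compactness, every point of $M$ is within a bounded leafwise distance of $\partial M$.

Let $T$ be a torus with an open disk removed. Glue $T\times S^1$ to $M$, capping each boundary circle of the foliation with a copy of $T$. This gives a closed manifold $Y$ with a co-oriented taut foliation. Every leaf has nonabelian fundamental group, so it is conformally hyperbolic, and Theorem~\ref{thm:univ} applies.

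Regard $\wt M$ as a subset of $\wt Y$. Each cusp $v$ is a plane, and the leaves of $\wt Y$ that meet it form a line $I_v$ in the leaf space. A leaf $L\in I_v$ meets $v$ in a single line, so $L\cap\wt M$ is connected. Let $V(L)$ be the set of cusps that meet $L$. Let $H_v\cong\pi_1(T)$ be the free group of rank two belonging to the lift of $T\times S^1$ adjacent to $v$. It contains $\lambda_v$, and it preserves every $L\in I_v$.

The leaves have injectivity radius bounded below, so $\lambda_v$ acts on $L\in I_v$ as a hyperbolic isometry. The line $L\cap v$ joins its two fixed points. Let $A_v(L)\subset\partial L$ be the closed arc cut off by this line on the side away from $\wt M$.

\begin{lemma}\label{lem:leaves}
\begin{enumerate}
\item[(a)] The arcs $A_v(L)$, for $v\in V(L)$, are pairwise disjoint. There is a constant $D$ such that, whenever $L\in I_v$, some path in $L\cap\wt M$ of length at most $D$ joins $v$ to another cusp.
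\item[(b)] A leaf $L\notin I_v$ is incomparable with some leaf in $I_v$.
\item[(c)] Let $Z$ be $\wt M$, or the closed positive side in $\wt M$ of a lift of $S$. Any two cusps meeting $Z$ are joined by a chain of cusps in which consecutive terms meet a common leaf of $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The surface $L\cap\wt M$ does not lie within bounded distance of $L\cap v$. If it did, its quotient by $\lambda_v$ would cover a compact leaf of Euler characteristic zero. Since every point of this surface is boundedly close to some cusp, we get $V(L)\neq\{v\}$. A leafwise path between two cusps persists in nearby leaves, and $I_v/\langle\mu_v\rangle$ is compact. This gives $D$.

The arcs $A_u(L)$ and $A_v(L)$ have disjoint interiors when $u\neq v$. If they shared one endpoint, then $\lambda_u$ and $\lambda_v$ would share both fixed points, by discreteness. Then $L\cap\wt M$ would lie in the strip between $L\cap u$ and $L\cap v$, which we have just excluded.

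(b) We may assume that $v$ lies on the positive side of $L$. Suppose $L$ is comparable with every leaf in $I_v$. Take a compact transversal from $L$ to some $L_0\in I_v$. Every leaf of $I_v$ below $L_0$ separates $L$ from $L_0$, and so meets this transversal. But infinitely many of these leaves are lifts of one compact leaf of $Y$, which is impossible.

(c) For each cusp $v$, consider the points of $Z$ lying on leaves in $I_v$. These sets form an open cover of the connected space $Z$.
\end{proof}

\subsection{The circular order}
For $L\in I_v$, the group $H_v$ acts on $L$ as a nonelementary Fuchsian group. So it has no finite orbit in $\Su$. It therefore has a unique minimal closed invariant set $K_v\subset\Su$, and this set is infinite \cite[Proposition 5.6]{Ghys}. Every nonempty closed $H_v$-invariant set contains $K_v$. The limit set of $H_v$ in $\partial L$ lies in $A_v(L)$, so
\begin{equation}\label{eq:K}
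K_v\subset\core(\phi_L)\cap\phi_L^{-1}\big(A_v(L)\big)\qquad\text{for all }L\in I_v.
\end{equation}

\begin{lemma}\label{lem:circ}
There is a $\Gamma$-invariant circular order on $V$ such that:
\begin{enumerate}
\item[(a)] $V\setminus\{v\}$ embeds in $\R$ as an ordered set, equivariantly for an action of the stabilizer of $v$ in which $\lambda_v$ has no fixed points;
\item[(b)] two pairs of cusps in $V(L)$ are linked exactly when the corresponding pairs of arcs in $\partial L$ are linked;
\item[(c)] if $L$ and $L'$ are incomparable, then $V(L)$ and $V(L')$ are disjoint and unlinked.
\end{enumerate}
\end{lemma}

\begin{proof}
For $L\in I_v$, consider the open arc $O_v=\phi_L^{-1}(\partial L\setminus A_v(L))$. It misses $K_v$, and $\lambda_v$ acts on it without fixed points. It contains $K_w$ for each $w\in V(L)\setminus\{v\}$. Hence $O_v$ is the union of the arcs in $\Su\setminus K_v$ that join points of $K_w$ to their $\langle\lambda_v\rangle$-translates. As $w$ also meets all nearby leaves, $O_v$ is locally constant in $L$. So it does not depend on $L$.

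We claim that $K_x\subset O_v$ for every $x\neq v$. This holds when $x$ and $v$ meet a common leaf. By Lemma~\ref{lem:leaves}(c), it suffices to pass from $x$ to $y$ when both meet a leaf $L\notin I_v$. Choose $L'\in I_v$ incomparable with $L$. By Theorem~\ref{thm:univ} and \eqref{eq:K}, the map $\phi_{L'}$ is constant on $K_x\cup K_y$. Since $O_v$ is a union of fibers of $\phi_{L'}$, the claim follows.

Let $J_v$ be the smallest closed arc that contains $K_v$ and misses $O_v$. For $x\neq v$ we have $K_x\subset O_v$ and $K_v\subset O_x$, and so $J_x\subset O_v$. The arcs $J_v$ are therefore pairwise disjoint, and they are permuted equivariantly. They define the circular order. It can be read off from any choice of one point in each $K_v$.

Part (a) follows from the action on $O_v$, taking the initial points of the arcs $J_x$. Part (b) follows from \eqref{eq:K} and the monotonicity of $\phi_L$.

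For (c), incomparable leaves meet no common cusp. Let $I$ be a gap of $\phi_{L'}$ whose closure contains $\core(\phi_L)$. Each $K_x$ with $x\in V(L)$ has points in $I$, and each $K_y$ with $y\in V(L')$ has points outside the closure of $I$.
\end{proof}

\subsection{Separating the cusps}
The next lemma is where we use that $S$ is not a fiber.

\begin{lemma}\label{lem:acyl}
Only finitely many lifts of $S$ meet two given distinct cusps.
\end{lemma}

\begin{proof}
Suppose infinitely many lifts meet both $v_0$ and $u\neq v_0$. These lifts have the form $\mu^k\wt S$, where $\wt S$ meets $v_0$ and has stabilizer $\pi_1(S)$. They lie in a single lift of $M_0$, so $\lambda$ and $\lambda_u$ are parabolics in $\pi_1(M_0)$ with different fixed points. The group they generate contains a loxodromic $h$. This element is null-homologous in $M$, and it preserves each of our lifts. So $\mu^{-k}h\mu^k\in\pi_1(S)$ for infinitely many $k$.

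The embedded nonseparating surface $S$ is not a fiber of $M_0$, either by hypothesis or because it misses a component of $\partial M_0$. By work of Thurston and Bonahon \cite{Bon, Cny}, the group $\pi_1(S)$ is therefore geometrically finite. So it has only finitely many conjugacy classes of loxodromics with a given translation length.

It follows that $\mu^{-k}h\mu^k=g\mu^{-j}h\mu^jg^{-1}$ for some $j\neq k$ and $g\in\pi_1(S)$. Then $\mu^kg\mu^{-j}$ commutes with $h$ and is nonzero in $H_1(M;\Z)\cong\Z$. But the centralizer of $h$ in $\pi_1(M_0)$ is infinite cyclic, and it contains the nontrivial null-homologous element $h$. This is a contradiction.
\end{proof}

Let $S_v^k$, for $k\in\Z$, be the lifts of $S$ that meet $v$, numbered in the positive direction. Let $U_v^k$ be the set of cusps that meet the closed positive side of $S_v^k$ in $\wt M$. These sets decrease as $k$ increases.

\begin{lemma}\label{lem:unlinked}
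Let $u\neq v$. For all large $k$, the sets $U_u^k$ and $U_v^k$ are disjoint and unlinked. In particular $\bigcap_kU_v^k=\{v\}$.
\end{lemma}

\begin{proof}
Consider the tree dual to the lifts of $S$. Each cusp determines an oriented line in this tree. By Lemma~\ref{lem:acyl}, the lines of $u$ and $v$ have different forward ends. So for large $k$, the closed positive sides $Z_u$ of $S_u^k$ and $Z_v$ of $S_v^k$ are disjoint.

A positive transversal cannot leave the positive side of a leaf. Hence each leaf meeting $Z_u$ is incomparable with each leaf meeting $Z_v$. In particular, $U_u^k$ and $U_v^k$ are disjoint.

Take two cusps in $U_u^k$ and two in $U_v^k$, and join each pair by a chain as in Lemma~\ref{lem:leaves}(c). By Lemma~\ref{lem:circ}(c), no step of the first chain is linked with a step of the second. So the ends of the first chain lie on the same side of each step of the second chain. Hence the ends of the second chain lie on the same side of the ends of the first.
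\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fol}]
Reverse the circular order if necessary so that $\lambda$ moves $V\setminus\{v_0\}$ forward. In the action of Lemma~\ref{lem:circ}(a), conjugate $\lambda$ to the unit translation. Let $\iota\colon P\to\R$ be the translation number. It is a homomorphism with $\iota(\lambda)=1$.

For $x,y\neq v$, write $x\sim_vy$ if the closed interval between them in $V\setminus\{v\}$ misses some $U_v^k$. By Lemma~\ref{lem:unlinked}, this is an equivalence relation. Its classes are intervals, and it is $\Gamma$-equivariant. Each $U_v^k$ contains a $\langle\lambda_v\rangle$-orbit in $V\setminus\{v\}$, so $x\not\sim_v\lambda_vx$. Thus the classes are bounded. Fix $x_0\neq v_0$ and put
\[
b(x)=\sup\{\iota(\gamma):\gamma\in P\text{ and }\gamma x_0\leq x'\text{ for some }x'\sim_{v_0}x\}.
\]
This function is finite, nondecreasing, and constant on equivalence classes. It satisfies $b(\gamma x)=b(x)+\iota(\gamma)$.

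\smallskip
\emph{Proof of} (S1). Let $u,v,x$ be distinct. Choose $k$ so that $U_u^k$ and $U_v^k$ are disjoint, unlinked, and do not contain $x$. If $x\sim_uv$, then $x\in B_u(v)$. Otherwise there is a $u'\in U_u^k$ such that $\{u,u'\}$ separates $x$ from $v$. All of $U_v^k$ lies on the side of $\{u,u'\}$ that contains $v$. So the interval between $x$ and $u$ in $V\setminus\{v\}$ misses $U_v^k$. Hence $x\sim_vu$, and $x\in B_v(u)$.

\smallskip
\emph{Proof of} (S2). First let $x$ and $y$ lie in $V(L)$ for some leaf $L$, and fix a path from $x$ to $y$ in $L\cap\wt M$. Suppose $t_v(x,y)$ is large. Since $\iota(\lambda)=1$, every $w\neq v$ has a translate $w'=\lambda_v^jw$ that lies strictly between $x$ and $y$ in $V\setminus\{v\}$. The pair $\{v,w'\}$ is then linked with $\{x,y\}$.

If $L\notin I_v$, choose $L'\in I_v$ incomparable with $L$, and take $w\in V(L')\setminus\{v\}$. Then $w'\in V(L')$, which contradicts Lemma~\ref{lem:circ}(c). So $L\in I_v$. Now take $w$ as in Lemma~\ref{lem:leaves}(a). Then $v$ is joined to $w'$ by a path of length at most $D$ in $L\cap\wt M$. By Lemma~\ref{lem:circ}(b), this path crosses the fixed path from $x$ to $y$. Only finitely many cusps come within distance $D$ of a compact set, so (S2) holds for $(x,y)$.

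Next, suppose (S2) holds for $(x,y)$ and $(y,y')$. Let $v\notin\{x,y,y'\}$ be a cusp at which $t_v(x,y')$ is large, while $t_v(x,y)$ and $t_v(y,y')$ are not. Then $v$ has $x,y,y'$ in three different sectors. By Lemma~\ref{lem:between}(b), there is at most one such $v$. So (S2) holds for $(x,y')$. By Lemma~\ref{lem:leaves}(c), it holds for all pairs.
\end{proof}

\section{Orderability of small surgeries}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:hs}]
Take a compact leaf of the foliation. Apply Proposition~\ref{prop:fib} if it is a fiber, and Proposition~\ref{prop:fol} if it is not. In both cases we get a sector system with $|\iota(\lambda)|\geq1$. If $0<|p/q|<1/(2+|\iota(\mu)|)$, then
\[
|\iota(\alpha)|\geq|q|-|p|\,|\iota(\mu)|>2|p|,
\]
so Corollary~\ref{cor:fill} applies. Shrink the interval to avoid the nonzero reducible slopes, and use Theorem~\ref{thm:brw}.

Finally, the foliation caps off to a taut foliation of $M(0)$ with a closed leaf of positive genus. So $M(0)$ is irreducible. It is orderable because its fundamental group maps onto $\Z$.
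\end{proof}

Satellite knots are handled by the next lemma. The slope $r/w^2$ is used in the same way in \cite{BGH3}.

\begin{lemma}\label{lem:sat}
Let $K\subset S^3$ be a satellite of $J$ with winding number $w\neq0$. Let $M$ and $M_J$ be their exteriors. If $M_J(r/w^2)$ is orderable and $M(r)$ is irreducible, then $M(r)$ is orderable.
\end{lemma}

\begin{proof}
Write $M=Q\cup M_J$ and $r=p/q$. The group $H_1(Q;\Z)$ is free on $\mu$ and $\lambda_J$, with $\mu_J=w\mu$ and $\lambda=w\lambda_J$. Define $\psi\colon\pi_1(Q)\to\Z$ by $\psi(\mu)=qw$ and $\psi(\lambda_J)=-p$. It kills $p\mu+q\lambda$. Its restriction to $\pi_1(\partial M_J)$ is $m\chi$, where $m\geq1$ and $\chi$ is a surjection to $\Z$ whose kernel has slope $r/w^2$.

Take a nontrivial $\rho\colon\pi_1(M_J)\to\Homeo^+(\R)$ that factors through $\pi_1(M_J(r/w^2))$. On $\pi_1(\partial M_J)$ it has the form $\gamma\mapsto f^{\chi(\gamma)}$. The homeomorphism $f$ has an $m$th root $h$, since it is conjugate to a translation on each interval complementary to its fixed set. Then $\rho$ and $\gamma\mapsto h^{\psi(\gamma)}$ combine to give a nontrivial action of $\pi_1(M(r))$ on $\R$. Apply Theorem~\ref{thm:brw}.
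\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every $M(r)$ with $|r|<1$ is irreducible, and $M(0)$ is orderable by Theorem~\ref{thm:brw}. So let $r=p/q$ with $q>|p|\geq1$.

Suppose some JSJ torus of $M$ has nonzero winding number. Take an innermost one, bounding the exterior of a companion $J$. Winding numbers multiply, so all JSJ tori of $M_J$ have winding number zero. If $K$ is fibered, then so is $J$ \cite[Theorem 4.2]{EN}. Since $|r/w^2|\leq|r|$, Lemma~\ref{lem:sat} lets us replace $K$ by $J$. We may therefore assume that every JSJ torus of $M$ has winding number zero. If $K$ is fibered, there are then no such tori, since the commutator subgroup of $\Gamma$ is free.

We can choose a minimal genus Seifert surface $S$ inside $M_0$. To see this, make $S$ meet the tori of $\partial M_0\setminus\partial M$ in essential curves. On each torus these curves cancel in homology. So the part of $S$ outside $M_0$, which contains no disks, can be replaced by annuli parallel to these tori. After discarding closed components, the genus has not increased. There are now three cases.

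\smallskip
\emph{Case 1: $M_0$ is Seifert fibered.} Then $S$ is horizontal, so it meets every component of $\partial M_0$. Thus $M=M_0$, and $K$ is a torus knot. For $|r|<1$, the manifold $M(r)$ is Seifert fibered and is not an $L$-space \cite{OS}. So it is orderable by \cite[Theorem 4]{BGW}.

\smallskip
\emph{Case 2: $M$ is hyperbolic and fibered.} We use Theorem~\ref{thm:fibfacts}(b). If $\delta=a\mu+\lambda$ with $|a|\geq2$, then
\[
\Delta(\alpha,\delta)\geq2q-|p|>q\geq\max(2,|p|),
\]
and Corollary~\ref{cor:fib} applies. If $\delta=\mu$, then $\Delta(\alpha,\delta)=q$, and the corollary applies unless $r=\pm1/2$. For those two slopes, $M(r)$ is a $\Z$-homology sphere with a co-orientable taut foliation by Theorem~\ref{thm:fibfacts}(c). Every such manifold is orderable \cite[Lemma 0.4]{BB}.

\smallskip
\emph{Case 3: $M_0$ is hyperbolic and $K$ is not fibered.} Theorem~\ref{thm:gabai} and Proposition~\ref{prop:fol} give a sector system with $\iota(\lambda)=1$. Since $M(\mu)=S^3$ is simply connected, Corollary~\ref{cor:fill} applied to $\mu$ forces $|\iota(\mu)|\leq2$. Hence
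\[
|\iota(\alpha)|\geq q-2|p|.
\]
Suppose $|r|<1/3$. Then $q-2|p|>|p|$, and also $q-2|p|>2$ unless $r=\pm1/4$. So apart from these two slopes, $M(r)$ is orderable by Corollary~\ref{cor:fill} and Theorem~\ref{thm:brw}. Finally, Boyer, Gordon, and Hu \cite{BGH3} proved that $1/q$-surgery on a nontrivial knot is orderable whenever $|q|\geq3$. This covers $r=\pm1/4$.
\end{proof}

\section{Open questions}\label{sec:open}

\begin{enumerate}
\item Is $M(r)$ orderable for all $r\in(-1,1)$ when $K$ is not fibered? Our constant $1/3$ comes from the bound $|\iota(\mu)|\leq2$ in Case 3. The slopes $\pm1/2$ and $\pm2/3$ are also left open in \cite{BGH3}.

\item Does every hyperbolic $\Z$-homology solid torus have a sector system with $\iota(\lambda)\neq0$? This would remove the foliation hypothesis from Theorem~\ref{thm:hs}. Our proof of Lemma~\ref{lem:circ}(a) needs $\lambda_v$ to preserve every leaf that meets $v$.

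\item Does every hyperbolic knot with a positive $L$-space surgery have degeneracy slope at least $2g+1$? If so, Theorem~\ref{thm:degen} orders all of its surgeries that are not $L$-spaces.

\item Do the actions of Theorem~\ref{thm:fill} come from taut foliations? In particular, do the fillings in Theorem~\ref{thm:degen} all carry taut foliations?
\end{enumerate}

\end{document}
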